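\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\hh}{\mathfrak h}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\bU}{\bar U}
\newcommand{\bV}{\bar V}
\newcommand{\bD}{\bar D}
\newcommand{\Lb}{\underline L}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Global stability of Minkowski space-time in harmonic gauge\\ for data in $H^s$, $s>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

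\section{Introduction}

This paper concerns the stability of Minkowski space-time under rough perturbations. We show that it suffices for the perturbation to be small in a weighted Sobolev space $H^s$ with $s>2$. The earlier theorems without symmetry require at least three derivatives, and in harmonic gauge even the local theory fails at $s=2$. We work with the Einstein-scalar field equations
\begin{equation}\label{E}
R_{\mu\nu}=\pa_\mu\psi\,\pa_\nu\psi,\qquad \Box_g\psi=0,
\end{equation}
which contain the vacuum equations as the case $\psi=0$. Minkowski space-time is the solution $g=m=-dt^2+\sum(dx^i)^2$, $\psi=0$ on $\R^{1+3}$.

Cauchy data for \eqref{E} consist of a Riemannian metric $g_0$ on $\R^3$, a symmetric 2-tensor $k_0$ and two functions $\psi_0,\psi_1$, subject to the constraints
\begin{equation}\label{constr}
R(g_0)-|k_0|^2+(\tr k_0)^2=|\nabla\psi_0|^2+\psi_1^2,\qquad
\nabla^j{k_0}_{ij}-\nabla_i\tr k_0=-\psi_1\pa_i\psi_0 .
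\end{equation}
Choquet-Bruhat \cite{CB} solved the local Cauchy problem in the \emph{harmonic}, or \emph{wave coordinate}, gauge $\Box_gx^\mu=0$, where \eqref{E} becomes a system of quasilinear wave equations. The energy method applies to this system when $(g_0,k_0)\in H^s\times H^{s-1}$ with $s>5/2$. Bahouri--Chemin \cite{BC} and Tataru \cite{Tt} went below this exponent, and Klainerman--Rodnianski \cite{KR} and Smith--Tataru \cite{ST} reached all $s>2$. Ettinger--Lindblad \cite{EL} showed that local existence in $H^2$ is false in wave coordinates. In a different gauge the case $s=2$ is the bounded $L^2$ curvature theorem of Klainerman--Rodnianski--Szeftel \cite{KRS}.

The global theory has remained well above these exponents. The original proof of stability, by Christodoulou--Klainerman \cite{CK}, uses four derivatives of the metric. Lindblad--Rodnianski \cite{LR} found that the harmonic gauge can be used globally, because the equations satisfy their weak null condition; their theorem uses seven derivatives. Bieri \cite{Bi} lowered the requirement of \cite{CK} to three derivatives. Later work has sharpened the asymptotics and weakened the decay of the data, see \cite{HV,IP,S1,LOW}, down to the scale invariant rate treated by Shen \cite{S2}. None of it goes below three derivatives, and Shen \cite{S2} expects $s=5/2$ to be the limit of his method. Klainerman \cite{K2} conjectured that stability holds under a scale invariant condition at the level $s=3/2$. A spherically symmetric analogue was proved by Shen--Wan \cite{SW}. Without symmetry, the first question is the following, compare \cite[Section 1.3]{S2}.

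\medskip\noindent
{\bf Stability of Minkowski space-time at low regularity:}
\emph{Is Minkowski space-time globally stable at the regularity for which the Einstein equations are known to be locally well posed?}
\medskip

We answer this affirmatively for the whole range $s>2$ of the harmonic gauge. Set
\[
\|f\|_{H^s_\tau}=\|f\|_{H^s(|x|<2)}+\sup_{j\ge1}\,2^{j\tau}\|f(2^j\,\cdot)\|_{H^s(1/2<|x|<2)} .
\]
Thus $\tau$ is the rate of decay. The term $M/r$ that carries the mass is allowed when $\tau\le1$. We write $g_E$ for the Euclidean metric.

\begin{theorem}\label{main}
Let $s>2$ and $\tau>3/4$. There are constants $\de,\ve_0,C>0$ with the following property. Let $(g_0,k_0,\psi_0,\psi_1)$ be a smooth solution of \eqref{constr} on $\R^3$ with
\begin{equation}\label{small}
\|(g_0-g_E,\psi_0)\|_{H^s_\tau}+\|(k_0,\psi_1)\|_{H^{s-1}_{\tau+1}}\le\ve\le\ve_0 .
\end{equation}
Then its maximal globally hyperbolic development is causally geodesically complete, and it is covered by one system of wave coordinates $(t,x)\in\R^{1+3}$.

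The solution converges to Minkowski space-time in the following sense. To each point $p=(t,x)$ we can attach, independently of the data, a Lorentz transformation $\Lambda_p$ and a length $\lambda_p\ge C^{-1}(1+|t|+r)^{3/4-2\de}$, where $r=|x|$, such that $(g_p,\psi_p)(z)=(\Lambda_p^Tg\Lambda_p,\psi)(p+\lambda_p\Lambda_pz)$ obeys
\begin{equation}\label{conv}
\|(g_p-m,\psi_p)\|_{H^{2+\de}(\{z\in\R^4:\,|z|<1\})}\le C\ve\,(1+|t|+r)^{-\de}.
\end{equation}
In particular, let $h=g-m$, $L=\pa_t+\pa_r$, $\Lb=\pa_t-\pa_r$, and let $S_1,S_2$ be orthonormal vectors tangent to the spheres. Then for $t\ge0$
\begin{equation}\label{point}
\ga^2|h_{LL}|+\ga|h_{LS_i}|+|h_{S_iS_j}|+|h_{L\Lb}|+|\psi|+\ga^{-1}|h_{\Lb S_i}|+\ga^{-2}|h_{\Lb\Lb}|\le C\ve(1+t+r)^{-\de}.
\end{equation}
Here $\ga$ is the Lorentz factor of $\Lambda_p$, and $\ga^2\approx(1+t+r)\big/\big(|t-r|+(1+t+r)^{1/2-4\de}\big)$.
\end{theorem}

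As in \cite{KR,KRS}, smoothness is only a qualitative assumption: no norm other than \eqref{small} enters the constants. We can therefore pass to the limit.

\begin{cor}\label{rough}
If $\ve_0$ is small enough, every solution of \eqref{constr} satisfying \eqref{small}, smooth or not, is the data of a solution $(g,\psi)\in H^{2+\de}_{loc}(\R^{1+3})$ of \eqref{E} in wave coordinates which obeys \eqref{conv} and \eqref{point}.
\end{cor}

For $s<5/2$ these data can have unbounded Christoffel symbols and an unbounded second fundamental form.

The proof is different from the earlier ones. We commute with no vector fields, construct no optical function and never examine the quadratic terms of the equations. Global existence is deduced from three facts: the local theorem of \cite{ST}, the invariance of the equations under Lorentz transformations and dilations, and the divergence form of the wave coordinate condition.

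The result is less precise than the smooth theory in other respects. The decay rate in \eqref{point} is far from sharp, and near the light cone \eqref{point} does not assert that $h_{\Lb S_i}$ and $h_{\Lb\Lb}$ are bounded. The condition $\tau>3/4$ is weaker than the decay assumed in \cite{CK,LR} but stronger than that in \cite{Bi,S1,S2}. We do not treat the endpoint $s=2$, which would require another gauge, nor the conjecture of \cite{K2}.

\section{Strategy of the proof and outline of the paper}

\subsection{Notations and conventions}
\begin{itemize}
\item We fix $0<\de\le1/100$ with $2+\de\le s$ and $3/4+9\de\le\tau$. Since lowering $s$ and $\tau$ weakens \eqref{small}, from now on
\begin{equation}\label{param}
s=2+\de,\qquad \tau=\tfrac34+9\de,\qquad a=\tfrac12-4\de,\qquad b=\tfrac32+\de .
\end{equation}
\item The constants in $\les$ and $\approx$ depend only on $\de$.
\item Indices are raised and lowered with $m$, and $\Box=m^{\alpha\beta}\pa_\alpha\pa_\beta$. The words causal and null, and the causal past $J^-$, refer to $m$ unless $g$ is mentioned.
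\item $p,q$ are points of $\R^{1+3}$, and a subscript $p$ on a geometric quantity means its value at $p$. We write $\jx=(1+r^2)^{1/2}$, $S=x^\alpha\pa_\alpha$ and $\phi[t]=(\phi(t),\pa_t\phi(t))$.
\item $B^R$ is the ball $|z|<R$ in $\R^4$ and $B=B^1$. On an open set, $H^s$ carries the Sobolev--Slobodeckij norm.
\end{itemize}

\subsection{Strategy of the proof}
This subsection is only a guide, and nothing in it is used later.

The energy argument of \cite{LR} needs the relevant components of $\pa h$ to have an $L^1_tL^\infty_x$ norm of size $\ve\ln t$. For $s<5/2$ this fails already for free waves. A pulse of frequency $\lambda$, thickness $\lambda^{-1}$, width $1$ and $H^s$ norm $\ve$ has $|\pa h|\approx\ve\lambda^{3/2-s}$, and it keeps its shape until $t\approx\lambda$. The norm in question is then $\ve t^{5/2-s}$.

\medskip\noindent{\bf Boosted boxes.}
An observer who follows the pulse sees it redshifted. We cover space-time by boxes of extent $V\approx t+r$ in $t+r$, of extent $U\approx|t-r|+V^a$ in $t-r$, and of width $\rho\approx(UV)^{1/2}$. A boost and a dilation turn each box into the unit ball and preserve the equations. If the solution is small in $H^s$ on each rescaled box, the local theory continues it by one more layer of boxes. Each layer costs a constant factor. To recover it we show that the solution forgets its size over many layers.

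\medskip\noindent{\bf High frequencies.}
These travel along null lines. For an outgoing wave near $t=r$ the square of the box norm is proportional to $U^{2s-2}/V$, which decays if $a(2s-2)<1$. For a wave that enters this zone from outside, the box norm can grow like $U^{-3/2}$ as $U$ decreases from $V$ to $V^a$. The decay of the data pays for this if $\tau>\frac32(1-a)$. The two conditions explain \eqref{param}. Larger growth under the change of frame is excluded because the wave coordinate condition makes the polarization orthogonal to the direction of propagation.

\medskip\noindent{\bf Low frequencies.}
Averages of the solution over a box are computed with the fundamental solution of $\Box$. Some components of the source are strongly amplified by the relative boost of two boxes. However, the source is divergence free, so the fundamental solution can be changed by a gauge transformation. In the radial gauge the dangerous components drop out.

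\medskip
Several ingredients are borrowed. The frames are related to the hyperboloidal ones of \cite{K1,LM}, and Lorentz rescaling is familiar from harmonic analysis \cite{Wo}. The radial gauge is the Fock--Schwinger gauge of field theory. For high frequencies we use the defect measures of G\'erard \cite{Ge} and Tartar \cite{Ta}, whose transport by the wave equation was studied in \cite{FM}, in an argument by contradiction of the kind used in control theory \cite{Le}. Huneau--Luk \cite{HL} have applied such measures to the Einstein equations for a different purpose.

In {\bf Section 3} we write down the equations and the local theory. {\bf Sections 4 and 5} contain the geometry of the boxes. In {\bf Section 6} we state the main estimate and prove the continuation lemma. {\bf Section 7} treats low frequencies. {\bf Section 8} treats high frequencies and closes the argument. {\bf Section 9} proves geodesic completeness. The transport of the defect measure and Corollary \ref{rough} are proved in the appendices.

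\section{The Einstein equations in wave coordinates}

We use the unknowns customary in post-Minkowskian theory \cite{Bl},
\[
\hh^{\mu\nu}=\sqrt{|\det g|}\,(g^{-1})^{\mu\nu}-m^{\mu\nu},\qquad \phi=(\hh,\psi).
\]
The map $h\mapsto\hh=-h+\frac12m\tr h+O(h^2)$ is a diffeomorphism near $0$ and commutes with Lorentz transformations. By the chain rule, the reduced Einstein equations \cite[Section 3]{LR} and the wave coordinate condition become
\begin{gather}
(m^{\alpha\beta}+\hh^{\alpha\beta})\pa_\alpha\pa_\beta\phi=F(\hh)(\pa\phi,\pa\phi),\label{red}\\
\pa_\mu\hh^{\mu\nu}=0.\label{wc}
\end{gather}
Here $F$ is a quadratic form depending smoothly on $\hh$. The reduced equations are built by contractions with $g$ and $g^{-1}$, and each term contains two derivatives. Hence each of \eqref{red} and \eqref{wc} is invariant under
\begin{equation}\label{sym}
\phi\mapsto\big(\Lambda^{-1}\hh\,(\Lambda^{-1})^T,\psi\big)(p+\lambda\Lambda z),\qquad \Lambda\text{ Lorentz},\quad\lambda>0 .
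\end{equation}

At $t=0$ we set $g=-dt^2+g_0$, $\pa_tg_{ij}=-2{k_0}_{ij}$ and $\psi[0]=(\psi_0,\psi_1)$, and we determine $\pa_tg_{0\mu}$ from \eqref{wc}. Since $H^s(\R^3)$ is an algebra which acts on $H^{s-1}$, \eqref{small} gives
\begin{equation}\label{data}
\|\phi[0]\|_{H^s_\tau\times H^{s-1}_{\tau+1}}\les\ve .
\end{equation}
By \cite{CB}, a smooth solution of \eqref{red} with these data satisfies \eqref{wc}, and hence \eqref{E}, in the domain of dependence of $\{t=0\}$.

The following is the one deep result that we quote.

\begin{theorem}[Smith--Tataru \cite{ST}]\label{ST}
Consider on $\R^{1+3}$ the equation $G^{\alpha\beta}(\phi)\pa_\alpha\pa_\beta\phi=Q(\phi)(\pa\phi,\pa\phi)$, where $G$ is Lorentzian, $G^{00}=-1$, and $G$, $G^{-1}$ and the quadratic form $Q$ are smooth and bounded with all derivatives. For $s>2$ there are $t_*,C_*>0$ such that, if $\|\phi[0]\|_{H^s\times H^{s-1}}\le1$, there is a unique solution on $|t|\le t_*$ with $\phi[\cdot]\in C(H^s\times H^{s-1})$ and $\pa\phi\in L^2_tL^\infty_x$. It obeys $\|\pa\phi\|_{L^2_tL^\infty_x}\le C_*$.
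\end{theorem}

The notation of \cite{ST} is scalar. The theorem and its proof apply equally to a vector $\phi$ whose components all have the same principal part, and this is the form in which it is applied to the Einstein equations, see \cite{EL}. The system \eqref{red} has this form once we divide by $1-\hh^{00}$ and cut off the coefficients outside a neighborhood of $\phi=0$.

\begin{prop}\label{local}
Let $\phi[0]\in C_c^\infty(\R^3)$ and $\|\phi[0]\|_{H^s\times H^{s-1}}\le\eta$, with $\eta$ sufficiently small. Then \eqref{red} has a smooth solution on $|t|\le10$, and there
\[
\sup_t\|\phi[t]\|_{H^s\times H^{s-1}}+\|\phi\|_{H^s_{t,x}}\les\eta,\qquad \|\pa\phi\|_{L^2_tL^\infty_x}\les\eta^{1/2}.
\]
\end{prop}

\begin{proof}
The data of $\phi(\eta^{-1}\cdot)$ have norm at most $\eta^{5/2-s}\le1$. Applying Theorem \ref{ST} and scaling back, we get a solution on $|t|\le t_*/\eta$ with $\|\pa\phi\|_{L^2L^\infty}\le C_*\eta^{1/2}$. For $|t|\le11$ we use the classical energy inequality \cite{Tay}
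\begin{equation}\label{energy}
\|\phi[t]\|_{H^\sigma\times H^{\sigma-1}}\le C_\sigma\|\phi[0]\|_{H^\sigma\times H^{\sigma-1}}\exp\big(C_\sigma\|\pa\phi\|_{L^1L^\infty}\big),\qquad\sigma\ge1 .
\end{equation}
It shows that the solution stays smooth, and it bounds $\phi[t]$. In particular $\phi$ stays where the coefficients were not changed. The equation and its time derivative now give $\|\pa_t^j\phi\|_{L^\infty H^{s-j}}\les\eta$ for $j\le3$. After a cutoff in time, the space-time bound follows from $\langle\xi\rangle^s\les\langle\xi'\rangle^s+|\xi_0|^3\langle\xi'\rangle^{s-3}$, where $\xi=(\xi_0,\xi')$.
\end{proof}

\section{The boosted frame}

In the region $\mathcal D=\{t>-\jx/2\}$ define
\[
u=t-\jx,\qquad V=t+\jx,\qquad U=(u^2+V^{2a})^{1/2},\qquad A=U-u,\qquad \TT=\ln(V/A).
\]
With $u_-=\max(-u,0)$ we have
\begin{equation}\label{A}
V^a\le U\les V,\qquad \jx+U\approx V,\qquad A\le2U,\qquad 2u_-\le A\le2u_-+V^a .
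\end{equation}
The function $\TT$ will serve as time. Our observers move along
\[
X=S+A\,\pa_t=(\jx+U)\pa_t+x^i\pa_i .
\]
Set $\rho^2=-m(X,X)=1+2U\jx+U^2$, $T=X/\rho$ and $\ga=T^0$. Then
\[
\rho\approx(UV)^{1/2},\qquad \ga\approx(V/U)^{1/2},\qquad U\ga\approx\rho\approx V/\ga .
\]
The observer at $p$ measures vectors with the Euclidean norm
\[
|Y|_p^2=m(Y,Y)+2\,m(Y,T_p)^2,
\]
which we extend to tensors. We omit the subscript when a field is measured at the point where it is evaluated. Note that $|\pa_t|\approx\ga$, and that $|Y|\approx-m(T,Y)$ for future causal $Y$.

The size of the solution will be described by the continuous weight
\begin{equation}\label{W}
W=W_\pm\ \text{ for }\pm u\ge0,\qquad W_+=V^{-2\de}\Big(\frac U{V^a}\Big)^{\de},\qquad W_-=V^{-2\de}\Big(\frac U{V^a}\Big)^{-b}.
\end{equation}
Everywhere $W_-\le W\le W_+\les V^{-\de}$.

\begin{lemma}\label{geom}
(i) If $Y$ is future causal, then $du(Y)\ge0$, $dV(Y)\ge0$, $-m(X,Y)\ge UY^0$ and $d\TT(Y)\approx|Y|/\rho$.

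(ii) For every $Y$ we have $|du(Y)|\les U|Y|/\rho$, and the derivatives along $Y$ of
\begin{equation}\label{list}
\TT,\quad\ln U,\quad\ln V,\quad\ln A,\quad\ln W,\quad\ln\rho,\quad\ln|Z|
\end{equation}
are $O(|Y|/\rho)$. Here $Z$ is any nonzero constant vector or 2-tensor.

(iii) $S\TT\ge0$ for $t\ge0$.
\end{lemma}

\begin{proof}
The signs of $du(Y)$ and $dV(Y)$ follow from $|\nabla\jx|<1$. Since $V^{2a}=A(U+u)$,
\begin{equation}\label{dA}
dA=-\frac AU\,du+\frac{aV^{2a}}{UV}\,dV,\qquad d\TT=\frac{du}U+\Big(1-a-a\frac uU\Big)\frac{dV}V .
\end{equation}
The last coefficient lies between $8\de$ and $1$. Also
\[
-m(X,Y)=\jx\,du(Y)+UY^0=\big(\jx+\tfrac U2\big)du(Y)+\tfrac U2\,dV(Y).
\]
For future causal $Y$ this gives $\rho|Y|\approx V\,du(Y)+U\,dV(Y)\approx\rho^2d\TT(Y)$, which proves (i).

Any $Y$ is the difference of two future causal vectors of norm $\les|Y|$. Hence $|du(Y)|/U+|dV(Y)|/V\les|Y|/\rho$, which takes care of the first five functions in \eqref{list}. The derivative of $X$ along $Y$ is $Y+dA(Y)\pa_t$, and its norm is $\les(1+A\ga/\rho)|Y|\les|Y|$. This gives the claim for $\ln\rho$ and shows that the derivative of $T$ has norm $\les|Y|/\rho$. The claim for $\ln|Z|$ follows.

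Finally $Su=u+\jx^{-1}$ and $SV=V-\jx^{-1}$, so that for $t\ge0$
\[
S\TT=(1-a)\frac{U+u}U\Big(1-\frac1{\jx V}\Big)+\frac{2t}{\jx UV}\ge0.\qedhere
\]
\end{proof}

For $p$ with $t_p\ge0$ let $\Lambda_p$ be the boost taking $\pa_t$ to $T_p$. Define the charts and the \emph{boxes}
\[
\Phi_p(z)=p+c_0\rho_p\Lambda_pz,\qquad B_p^R=\Phi_p(B^R),\qquad B_p=B_p^1 .
\]
We write $\phi_p$ for the field \eqref{sym} with $\lambda=c_0\rho_p$ and $\Lambda=\Lambda_p$. By Lemma \ref{geom}(ii) and a continuity argument along segments, we can fix $c_0>0$ so that $B_p^{10}\subset\mathcal D$, and so that on $B_p^{10}$ the functions \eqref{list} and $u/U_p$ differ from their values at $p$ by at most $1/10$. In particular, the charts of two overlapping boxes differ by an affine map which is bounded together with its inverse.

A \emph{net} in a set $\mathcal Q\subset\{t\ge0\}$ is a maximal family of points $q\in\mathcal Q$ whose boxes $B_q^{1/100}$ are disjoint. The boxes $B_q^{1/8}$ of a net cover $\mathcal Q$.

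For a general 2-tensor $Y$ a change of frame costs the square of the relative Lorentz factor:
\begin{equation}\label{crude}
|Y|_p\les m(T_p,T_q)^2\,|Y|_q .
\end{equation}
Both of our uses of the wave coordinate condition rest on the following improvement.

\begin{lemma}\label{alg}
Let $Y$ be a complex symmetric 2-tensor with $Y(T_p,\cdot)=Y(Z,\cdot)$ for some vector $Z$. Then $|Y|_p\les(1+|Z|_q^2)\,|Y|_q$.
\end{lemma}

\begin{proof}
By symmetry $Y(T_p,T_p)=Y(Z,Z)$. Therefore
\[
|Y|_p^2=Y_{\mu\nu}\bar Y^{\mu\nu}+4Z^\alpha Z^\beta Y_{\alpha\nu}\bar Y_\beta{}^\nu+4|Y(Z,Z)|^2 .
\]
The right side is Lorentz invariant, so it can be estimated in the frame at $q$.
\end{proof}

\section{The past of a box}\label{sec:past}

Fix $p$ with $t_p\ge0$. Choose a unit vector $\omega$ with $x_p=r_p\omega$, and put
\[
\ell_\omega=(1,\omega),\qquad y=t-x\cdot\omega,\qquad D=-m(X,\ell_\omega)=y+A=U+\jx-x\cdot\omega .
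\]
Then $y\ge u$ and $D\ge U$. Since $D=\rho|\ell_\omega|/\sqrt2$, it varies by a bounded factor on each box. At $p$ we have $D_p\approx U_p$ and $|\ell_\omega|_p\approx1/\ga_p$. It follows that $y\le C_0U_p$ on $B_p^2$, for some constant $C_0$.

Call $p$ \emph{exterior} if $u_p\le-V_p^a$. In that case $u\le-U_p/2$ on $B_p^2$. Define
\[
\PP_p=\{t\ge0,\ V\le2V_p,\ y\le C_0U_p,\ \TT\le\TT_p+1\},
\]
with the additional condition $u\le-U_p/2$ if $p$ is exterior. The functions $u,V,y,\TT$ do not decrease along future causal curves, so
\[
J^-(B_p^2)\cap\{t\ge0\}\subset\PP_p .
\]
If $p$ is not exterior, $\PP_p$ is star-shaped about the origin, by Lemma \ref{geom}(iii).

Quantities without a subscript now refer to a variable point $q\in\PP_p$, and
\[
\bU=U/U_p,\qquad \bV=V/V_p\le2,\qquad \bD=D/U_p .
\]
We say that $q$ is of \emph{type I} if $p$ is exterior or $\bU\ge C_0+3$, and of \emph{type II} otherwise. A \emph{cell} is the set of points of $\PP_p$ with a given type, a given sign of $u$, and $\bU,\bV,\bD$ in given dyadic intervals. On a cell, $U,V,D,A,\rho,W$ are constant up to bounded factors.

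\begin{lemma}\label{cells}
We have
\begin{align}
&\text{type I:}&&\bD\approx\bU\gtrsim1,&&W/W_p\les\bU^{-b}\bV^{1/2},&&m(T_p,T_q)^2\les\bU/\bV,\label{I}\\
&\text{type II:}&&\bU\le\bD\les1,&&W_+/W_p\les\bU^{\de}\bV^{-3\de},&&|S_q|_p\les\rho_p .\label{II}
\end{align}
A cell has volume $\les UV^2D$ and contains $\les D/U$ points of any net. Finally,
\begin{equation}\label{sum}
\sum_{\text{cells of type I}}\bU^{-\de}\bV^{\de}+\sum_{\text{cells of type II}}\bU^{\de}\bV^{\de}\les1 .
\end{equation}
\end{lemma}

\begin{proof}
The bounds for $\bD$ follow from $U\le D\le C_0U_p+2U$. If $u\ge0$ then $U\le y+V^a\le(C_0+2)U_p$. So points of type I have $u<0$, and
\[
W/W_p\le W_-/W_-(p)=\bU^{-b}\bV^{ab-2\de},\qquad ab-2\de\ge\tfrac12 .
\]
Points of type II occur only when $p$ is not exterior. Then $W_p\approx W_+(p)$, and $W_+/W_+(p)=\bU^\de\bV^{-(2+a)\de}$.

We have $T_p=\alpha\ell_\omega+\beta\ell_{-\omega}$ with $0<\alpha\le\ga_p$ and $\beta=D_p/(2\rho_p)\approx1/\ga_p$. Hence
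\[
|T_q|_p\approx-m(T_p,T_q)\les\ga_pD/\rho+\ga/\ga_p .
\]
For type I the right side is $\approx\ga_p/\ga+\ga/\ga_p\approx(\bU/\bV)^{1/2}$. For type II we get
\[
|S_q|_p\le\rho|T_q|_p+A|\pa_t|_p\les\ga_pU_p+V/\ga_p\les\rho_p .
\]

After integration over the rotations about $\omega$, the volume element is $2\pi r\,dt\,dr\,dy$. On a cell $|t-r|\les U$, $|t|+r\les V$ and $|y|\les D$, which gives the volume bound. The same inequalities hold on boxes centered in the cell. Each $B_q^{1/100}$ has volume $\approx\rho^4\approx U^2V^2$, which gives the count. For given $\bU$ and $\bV$ there are $O(1)$ cells of type I and $O(1+|\ln\bU|)$ cells of type II. This gives \eqref{sum}.
\end{proof}

Next we compare what two observers see of the same light ray. For a null vector $\ell=(1,\vartheta)$ put
\[
e_q=-m(X_q,\ell)=U+\jx-x\cdot\vartheta=\rho_q|\ell|_q/\sqrt2 .
\]
A \emph{polarization} for $\ell$ is a pair $\Pi=(Y,c)$, where $Y$ is a complex symmetric 2-tensor with $Y(\ell,\cdot)=0$ and $c\in\mathbb C$. We set $|\Pi|_q^2=|Y|_q^2+|c|^2$.

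\begin{lemma}\label{ray}
Let $q\in\PP_p$. Suppose that there are $q'\in B_q$ and $p'\in B_p^2$ with $p'=q'+\lambda\ell$, $\lambda\ge0$. Then every polarization for $\ell$ satisfies
\begin{equation}\label{K}
\rho_p^{-2}e_p^{2s-1}|\Pi|_p^2\les K_q\,\rho_q^{-2}e_q^{2s-1}|\Pi|_q^2,\qquad
K_q=\begin{cases}\bU^3\bV,&\text{type I},\\ \bU\bD^{-1}\bV^{7\de},&\text{type II}.\end{cases}
\end{equation}
Moreover, for any net in a subset of $\PP_p$,
\begin{equation}\label{Ksum}
\sum_qK_qW_q^2\les W_p^2 .
\end{equation}
\end{lemma}

\begin{proof}
The quantities at $p',q'$ are comparable to those at $p,q$. We have
\begin{equation}\label{XX}
X_{p'}=X_{q'}+\lambda\ell+(A_{p'}-A_{q'})\pa_t,\qquad -A_{q'}\le A_{p'}-A_{q'}\le V_{p'}^a .
\end{equation}
The last inequality follows from \eqref{A}, since $u_-$ does not increase along the ray.

\emph{Polarization.} By \eqref{XX}, $Y(T_{p'},\cdot)=Y(Z,\cdot)$ with $\rho_{p'}Z=X_{q'}+(A_{p'}-A_{q'})\pa_t$. Now $A\ga\les\rho$, and $V_p^a\ga\les V_p^{(1+a)/2}\les\rho_p$. Thus $|Z|_q\les1+\rho/\rho_p$, and Lemma \ref{alg} gives
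\begin{equation}\label{pol}
|\Pi|_p\les(1+\bU\bV)|\Pi|_q .
\end{equation}

\emph{Frequency.} By \eqref{XX}, $e_p\les e_q+V_p^a$, while $e_q\ge U\ge V^a$. So $e_p/e_q\les1$ for type I, and $e_p/e_q\les\bV^{-a}$ in all cases. We claim that for type II also
\begin{equation}\label{freq}
\bD\,e_p/e_q\les1 .
\end{equation}
This is clear if $e_q\ge V_p^a$. Otherwise $e_p\les U_p$, and
\[
\tfrac12|\vartheta-\omega|^2=-m(\ell,\ell_\omega)\le|\ell|_p|\ell_\omega|_p\les U_p/V_p .
\]
Since $r-x\cdot\omega=\frac r2|x/r-\omega|^2$, we obtain $D\le2e_q+r|\vartheta-\omega|^2\les e_q+\bV U_p$. Therefore $\bD e_p/e_q\les e_p/U_p+\bV^{1-a}\les1$, which is \eqref{freq}.

Now recall that $\rho^2/\rho_p^2\approx\bU\bV$. For type I the ratio to be estimated in \eqref{K} is $\les\bU\bV(1+\bU\bV)^2\les\bU^3\bV$. For type II it is $\les\bU\bV\,\bD^{-1}\bV^{-a(2s-2)}$, and $1-a(2s-2)\ge7\de$. This proves \eqref{K}.

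By Lemma \ref{cells}, a cell contributes to $W_p^{-2}\sum K_qW_q^2$ at most a constant times $\bU^{-2\de}\bV^2$ for type I, and $\bU^{2\de}\bV^{\de}$ for type II. So \eqref{Ksum} follows from \eqref{sum}.
\end{proof}

\section{Statement of the Main Theorem and beginning of the proof}

For $k\ge0$ let $\Omega_k=\{q\in\mathcal D:\TT_q<k\}$, and set
\[
\|\phi\|_k=\sup_{t_p\ge0}\,W_p^{-1}\,\|\phi_p\|_{H^s(\Phi_p^{-1}(B_p\cap\Omega_k))}.
\]

\begin{theorem}\label{main2}
If $\ve$ is sufficiently small, the solution of \eqref{red} with the data of Section 3 exists and is smooth on $\mathcal D$. For $t\ge0$ it satisfies \eqref{wc}, and
\begin{equation}\label{mainest}
\|\phi_p\|_{H^s(B)}\les\ve W_p .
\end{equation}
\end{theorem}

We first record what the local theory gives.

\begin{lemma}\label{start}
For small $\ve$ the solution exists on $\Omega_0$, and $\|\phi\|_0\les\ve$.
\end{lemma}

\begin{proof}
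The inequality $\TT<0$ is equivalent to $2t<U$. If $u\ge0$ it would give $V<V^a$, which is impossible. So $u<0$ and $3t<\jx+(2\jx)^{1/2}$ on $\Omega_0$. Hence
\[
\Omega_0\subset\{|t|<\jx/2+1/3\}\subset\{|t|\le r/2+1\}.
\]
On $\Omega_0$ we therefore have $A\approx U\approx V\approx\rho\approx\jx$, $\ga\approx1$, and
\begin{equation}\label{W0}
V^{-\tau}\les W\approx V^{-2\de-b(1-a)}\les V^{-3/4}.
\end{equation}
For $R\ge4$, multiply the data by a cutoff equal to $1$ on $R/8\le r\le4R$ and rescale by $R$. By \eqref{data}, Proposition \ref{local} applies with $\eta\approx\ve R^{-\tau}$. By finite speed of propagation this gives the solution, and the bound, on the part of $\Omega_0$ where $R\le r\le2R$. The part $r\le4$ is treated in the same way.
\end{proof}

\begin{lemma}\label{cont}
For every $L>0$ there is a constant $C_L$, independent of $k$, with the following property. A smooth solution of \eqref{red} on $\Omega_k$ with $\|\phi\|_k\le C_L^{-1}$ has a unique smooth extension to $\Omega_{k+L}$, and $\|\phi\|_{k+L}\le C_L\|\phi\|_k$.
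\end{lemma}

\begin{proof}
It suffices to treat one small value of $L$ and iterate. Let $\TT_p=k$, and use the chart $\Phi_p$, with $z=(z^0,z')$. On $B$, Lemma \ref{geom} gives $|d\TT|\les1$, and $d\TT(Y)\gtrsim|Y|$ for future causal $Y$. So there is a constant $0<c<1/10$ such that $d\TT(Y)>0$ whenever $Y\ne0$ and $|Y'|\le(1+4c)Y^0$. In particular the truncated cone
\[
\{|z'|<-(1+4c)z^0,\ -1/2<z^0<0\}
\]
lies in $B$ and in the region $\TT<k$.

Let $\chi$ be a fixed cutoff supported in this cone and equal to $1$ near $\{|z'|\le-(1+3c)z^0,\ -1/3\le z^0\le-1/4\}$. Then $\|\chi\phi_p\|_{H^s(\R^4)}\les W_p\|\phi\|_k$. By Fubini's theorem there is $\sigma\in[1/4,1/3]$ with
\[
\|(\chi\phi_p)[-\sigma]\|_{H^s\times H^{s-1}}\les W_p\|\phi\|_k .
\]
Solve \eqref{red} with these data by Proposition \ref{local}, and restrict the solution to
\[
\mathcal C_p=\{z^0>-\sigma,\ |z'|+(1+c)z^0<2c\sigma\}\supset B^{c/8}.
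\]
This solution has $H^s$ norm $\les W_p\|\phi\|_k$, and its speed of propagation is as close to $1$ as we wish. By the domain of dependence property of smooth solutions, it agrees with $\phi_p$ on the part of $\mathcal C_p$ where $\TT<k$. For the same reason the solutions attached to two different points agree where both are defined. Indeed, a past directed causal curve of either solution that starts in both cones stays in both until it has entered $\Omega_k$.

By Lemma \ref{geom}(i), if $L$ is small then every point with $|\TT-k|<L$ lies in $B_p^{c/16}$ for some $p$ with $\TT_p=k$. So we have extended $\phi$ to $\Omega_{k+L}$. In the chart of any box, each point of $\Omega_{k+L}$ has a neighborhood of fixed radius which lies in $\Omega_k$ or in one of the cones. Covering the box by boundedly many such neighborhoods gives the estimate.
\end{proof}

If $\|\phi\|_k$ is small, this lemma and the embedding $H^s(\R^4)\subset L^\infty$ give $|\phi|\les W\|\phi\|_k$ on $\Omega_k\cap\{t\ge0\}$. Hence $d\TT(Y)\approx|Y|/\rho$ also for vectors which are future causal for $g$. By Lemma \ref{geom}(ii), a $g$-causal curve in $\{t\ge0\}$ on which $\TT$ is bounded then has finite length. So every past inextendible $g$-causal curve reaches $t=0$. {\bf Therefore the solution with our data satisfies \eqref{wc} on $\Omega_k\cap\{t\ge0\}$.}

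\section{Low frequency estimates for the Einstein equations}

\begin{prop}\label{low}
Let $\phi$ be the solution with the data of Section 3, and suppose that $\ve$ and $M=\|\phi\|_k$ are small. If $1\le\TT_p\le k-3$, then for all $\varphi\in C_c^\infty(B)$
\[
\Big|\int\phi_p\cdot\varphi\,dz\Big|\les(\ve+M^2)\,W_p\,\|\varphi\|_{C^2}.
\]
\end{prop}

We use the notation of Section \ref{sec:past}, together with
\[
w(q)=\frac{|S_q|_p}{\rho_p},\qquad
\Gamma=\begin{cases}\bU/\bV,&\text{type I},\\ 1+(A\ga_p/\rho)^2,&\text{type II}.\end{cases}
\]
In a suitable gauge the fundamental solution will be bounded by $\Gamma/w$. We first show that this bound is summable.

\begin{lemma}\label{kernel}
$\displaystyle\ \sum_{\text{cells }E}\rho_p^{-2}\,W\,\Gamma\,(D/U)^{1/2}\,\|w^{-1}\|_{L^2(E)}\les W_p$.
\end{lemma}

\begin{proof}
Since $y=-m(S,\ell_\omega)$ and $t^2-r^2=-m(S,S)$,
\[
w\gtrsim|y|/U_p+|t^2-r^2|^{1/2}/\rho_p .
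\]
Integrating first in $y$, and then over $|t-r|\les U$, $t+r\les V$, we find
\[
\int_Ew^{-2}\les\iint\frac{U_p\rho_p\,r\,dt\,dr}{|t^2-r^2|^{1/2}}\les U_p\rho_pV\rho .
\]
We use this when $D\approx U$. When $D\ge4U$ on $E$ we have $y\ge D/2$, so that $\int_Ew^{-2}\les(U_p/D)^2UV^2D$. In the two cases $\rho_p^{-2}(D/U)^{1/2}\|w^{-1}\|_{L^2(E)}$ is bounded by a constant times $\bU^{1/4}\bV^{3/4}$ and $\bV$ respectively.

By \eqref{I}, a cell of type I therefore contributes
\[
\les W_p\,\bU^{-b}\bV^{1/2}\cdot\bU\bV^{-1}\cdot\bU^{1/4}\bV^{3/4}=W_p\,\bU^{-1/4-\de}\bV^{1/4}.
\]
For type II, $(A\ga_p/\rho)^2\approx A^2/(UU_p\bV)\les A/(U_p\bV)$. By \eqref{A} and \eqref{W}, $WA\les W_+V^a$ for either sign of $u$, and $V^a\le\bV^aU_p$. Hence $W\Gamma\les W_+\bV^{a-1}$. By \eqref{II} the cell contributes
\[
\les W_p\,\bU^\de\bV^{-3\de}\cdot\bV^{a-1}\cdot\bV^{3/4}=W_p\,\bU^\de\bV^{1/4-7\de}.
\]
Now sum with \eqref{sum}.
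\end{proof}

\begin{lemma}[Radial gauge]\label{radial}
Let $\Theta$ be a smooth symmetric 2-tensor on $\R^{1+3}$, supported where $w\les1$, with $|\pa^j\Theta|_p\les\rho_p^{-j}$ for $j\le2$. There is a 1-form $\Xi$, smooth away from the origin, such that
\[
x^\mu(\Theta_{\mu\nu}-\pa_\mu\Xi_\nu-\pa_\nu\Xi_\mu)=0,\qquad|\Xi|_p\les\rho_p,\qquad|\pa\Xi|_p\les w^{-1}.
\]
It is supported on the segments joining the origin to the support of $\Theta$.
\end{lemma}

\begin{proof}
After a boost and a dilation we may assume that $\rho_p=1$ and that $w=|x|$ is the Euclidean norm of $x\in\R^4$. For $H$ of bounded support,
\[
I[H](x)=-\int_1^\infty H(\lambda x)\,\lambda^{-2}d\lambda\qquad\text{solves}\qquad(S-1)I[H]=H .
\]
Put
\[
f=\tfrac12I[x^\mu x^\nu\Theta_{\mu\nu}]=-\tfrac12x^\mu x^\nu\int_1^\infty\Theta_{\mu\nu}(\lambda x)\,d\lambda,\qquad \Xi_\nu=I[x^\mu\Theta_{\mu\nu}-\pa_\nu f].
\]
Only $\lambda\les1/w$ contribute. So $|\pa^jf|\les w^{1-j}$ for $j\le2$, and the bounds for $\Xi$ and the claim on its support follow. Next,
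\[
(S-2)(x^\nu\Xi_\nu)=x^\mu x^\nu\Theta_{\mu\nu}-Sf=(S-2)f .
\]
Both $x^\nu\Xi_\nu$ and $f$ vanish for large $x$, so they are equal. Hence
$x^\mu(\pa_\mu\Xi_\nu+\pa_\nu\Xi_\mu)=(S-1)\Xi_\nu+\pa_\nu f=x^\mu\Theta_{\mu\nu}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
We treat $\hh$. The proof for $\psi$ is the same, with no gauge transformation and with $1\les\Gamma$ in place of the tensor estimates. Let $\varphi$ be a symmetric 2-tensor with $\|\varphi\|_{C^2}=1$.

\emph{The representation formula.} Let $\Psi$ be the solution of $\Box_z\Psi=\varphi$ which vanishes for large $z^0$. By Kirchhoff's formula it is supported in $J^-(B)\cap\{|z^0+|z'||\le2\}$, and $|\pa_z^j\Psi|\les\langle z\rangle^{-1}$ for $j\le2$. We carry it to the original coordinates by $\Phi_p$, transforming the indices with $\Lambda_p$. Since $|S_p|_p\les\rho_p+A_p\ga_p\les\rho_p$, we have $w\les\langle z\rangle$, and so $|\Psi|_p\les1/w$.

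Let $\zeta$ be a smooth function of $t/\jx$, equal to $0$ for $t\le\jx/8$ and to $1$ for $t\ge\jx/4$. The support of $d\zeta$ lies in $\Omega_0$, and $\zeta=1$ on $B_p$. With $N=\Box\hh$,
\begin{equation}\label{rep}
\int\hh_p\cdot\varphi\,dz=(c_0\rho_p)^{-2}\int_{\PP_p}\big(\zeta N^{\mu\nu}+[\Box,\zeta]\hh^{\mu\nu}\big)\Psi_{\mu\nu}\,dt\,dx .
\end{equation}

\emph{The sources.} For $q\in\PP_p$ the box $B_q$ lies in $\Omega_k$. In four dimensions the $L^2$ norm of $\Box\hh$ is invariant under dilations, and $H^s(B)\subset L^\infty\cap W^{1,4}$. So the equation \eqref{red} for $\phi_q$, and Lemma \ref{start}, give
\begin{equation}\label{source}
\|N\|_{L^2(B_q)}\les M^2W_q^2,\qquad\|[\Box,\zeta]\hh\|_{L^2(B_q)}\les\ve W_q .
\end{equation}
By Lemma \ref{cells}, the $L^2$ norm of either source on a cell is $\les(\ve+M^2)W(D/U)^{1/2}$. By the Cauchy--Schwarz inequality and Lemma \ref{kernel}, either source therefore makes an acceptable contribution when it is paired with a tensor $\Psi'$ that satisfies, on its support,
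\begin{equation}\label{need}
|\Psi'(q)|_q\les\Gamma/w .
\end{equation}
By \eqref{crude} and \eqref{I}, $\Psi$ itself satisfies \eqref{need} at points of type I. It also does so at points of type II in $\Omega_0$, where $|m(T_p,T_q)|\approx\ga_p\approx A\ga_p/\rho$. This settles the commutator term in \eqref{rep}, and the whole proposition when $p$ is exterior.

\emph{The gauge transformation.} Suppose that $p$ is not exterior. By \eqref{II} there is a constant $R_0$ such that $w\le R_0$ at all points of type II. Let $\chi$ be a cutoff equal to $1$ on $[0,R_0]$. Apply Lemma \ref{radial} to $\Theta=\chi(w)\Psi$, and set
\[
\Psi'_{\mu\nu}=\Psi_{\mu\nu}-\pa_\mu\Xi_\nu-\pa_\nu\Xi_\mu .
\]
Since $\PP_p$ is star-shaped, $\zeta\Xi$ is supported in $\PP_p$. By \eqref{wc}, $\pa_\mu N^{\mu\nu}=0$. Hence
\begin{equation}\label{ibp}
\int\zeta N^{\mu\nu}\Psi_{\mu\nu}=\int\zeta N^{\mu\nu}\Psi'_{\mu\nu}-2\int N^{\mu\nu}\,\Xi_\nu\,\pa_\mu\zeta .
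\end{equation}
We still have $|\Psi'|_p\les1/w$, so \eqref{need} holds at points of type I. At points of type II, $\Psi'(S,\cdot)=0$. This means that $\Psi'(T_q,\cdot)=\Psi'(Z,\cdot)$ with $Z=A\rho^{-1}\pa_t$, and $|Z|_p\approx A\ga_p/\rho$. Lemma \ref{alg}, with $p$ and $q$ interchanged, gives \eqref{need} there as well.

It remains to estimate the last integral in \eqref{ibp}. On the support of $d\zeta$ we have $|d\zeta|\les V^{-1}$ and $|\Xi|_q\les\ga_p\rho_p\approx V_p$. The part of this support in a dyadic range of $V$ is covered by $O(1)$ boxes, each of volume $\approx V^4$. By \eqref{source} and \eqref{W0}, the contribution to \eqref{rep} is
\[
\les\rho_p^{-2}\sum_{V\text{ dyadic}}M^2V^{-3/2}\cdot V^2\cdot V^{-1}V_p\les\frac{M^2}{U_p}\le M^2V_p^{-a}\les M^2W_p .\qedhere
\]
\end{proof}

\section{High frequency estimates for the Einstein equations}

We recall the definition of the defect measure \cite{Ge,Ta}. Let $O\subset\R^{1+3}$ be open, and let $v^n$ be vector valued functions converging weakly to $0$ in $H^s_{loc}(O)$. After passing to a subsequence, there is a Radon measure $\mu$ on $O\times\mathbb S^3$, with values in the nonnegative Hermitian matrices, such that
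\begin{equation}\label{mu}
\lim_{n\to\infty}\int\beta\Big(\frac\xi{|\xi|}\Big)|\xi|^{2s}\,\widehat{\chi_1v^n}\otimes\overline{\widehat{\chi_2v^n}}\,\frac{d\xi}{(2\pi)^4}=\int\chi_1\bar\chi_2\,\beta\,d\mu
\end{equation}
for all $\chi_1,\chi_2\in C_c^\infty(O)$ and $\beta\in C(\mathbb S^3)$. In this formula $|\xi|$ is the Cartesian norm. The next lemma is proved in Appendix A.

\begin{lemma}\label{transport}
Suppose in addition that $\sigma_nv^n$ are smooth solutions of \eqref{red} and \eqref{wc}, where $\sigma_n>0$ and $\sigma_n\to0$. Then
\begin{itemize}
\item[(a)] $\mu$ is supported where $\xi$ is null;
\item[(b)] almost everywhere, the range of the density of $\mu$ consists of polarizations for $\xi$;
\item[(c)] $\xi^\alpha\pa_{x^\alpha}\mu=0$.
\end{itemize}
\end{lemma}

The following proposition says that the solution cannot be much larger than its data while it remains small.

\begin{prop}\label{high}
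Let $\phi^n$ be solutions on $\Omega_{k_n}$, with data as in Section 3 of size $\ve_n$. Suppose that
\[
\|\phi^n\|_{k_n}\le M_n,\qquad M_n\to0,\qquad\ve_n/M_n\to0 .
\]
If $t_{p_n}\ge0$ and $\TT_{p_n}\le k_n-5$, then $\|\phi^n_{p_n}\|_{H^s(B)}/(M_nW_{p_n})\to0$.
\end{prop}

\begin{proof}
Suppose that along a subsequence the ratio is at least $\kappa>0$. By Lemmas \ref{start} and \ref{cont} we have $\|\phi^n\|_L\les C_L\ve_n$ for each fixed $L$ and large $n$. So $\TT_{p_n}\to\infty$ along this subsequence. Fix a large number $L$. We will show that $\kappa^2\les1/L$, with a constant independent of $L$, which is a contradiction.

\emph{Reduction to a fixed region.} Let $\{q_{n,j}\}$ be a net in
\[
\mathcal Q_n=J^-(B^2_{p_n})\cap\{t\ge0,\ \TT\ge\TT_{p_n}-L\}\subset\PP_{p_n}.
\]
Each $q_{n,j}$ is joined to $B^2_{p_n}$ by a causal segment. By Lemma \ref{geom}(i), $\int|\dot q|/\rho\les L$ on this segment, so the functions \eqref{list} change along it by $O(L)$. Hence the affine maps $\Phi_{p_n}^{-1}\Phi_{q_{n,j}}$, the ratios $W_{q_{n,j}}/W_{p_n}$, and their inverses are bounded in terms of $L$. By disjointness, so is the number of points in the net. Pass to a subsequence on which this number is constant and these maps and ratios converge.

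Fix a large $n_0$, and write $p$, $q_j$, $\mathcal Q$ for $p_{n_0}$, $q_{n_0,j}$, $\mathcal Q_{n_0}$. We may assume that for $n\ge n_0$ the maps $\Phi_{q_{n,j}}^{-1}\Phi_{p_n}\Phi_p^{-1}\Phi_{q_j}$ are within $1/100$ of the identity on $B$, and that $W_{q_{n,j}}/W_{p_n}\le2W_{q_j}/W_p$. Define $v^n$ by
\[
v^n_p=\sigma_n^{-1}\phi^n_{p_n},\qquad\sigma_n=M_nW_{p_n}/W_p\to0 .
\]
By \eqref{sym}, $\sigma_nv^n$ solves \eqref{red} and \eqref{wc} on the fixed open set $O=\bigcup_jB_{q_j}^{1/2}\supset\mathcal Q$. Moreover
\begin{equation}\label{vj}
\|v^n_{q_j}\|_{H^s(B^{1/2})}\les W_{q_j},\qquad\|v^n_p\|_{H^s(B)}\ge\kappa W_p ,
\end{equation}
with a constant independent of $L$. Proposition \ref{low} applies at the points $q_{n,j}$, and $(\ve_n+M_n^2)/M_n\to0$. Hence $v^n\to0$ weakly in $H^s_{loc}(O)$. Let $\mu$ be a defect measure of this sequence.

\emph{The flux through a box.} Let $\mathcal R$ be the set of \emph{rays} through $B_p^2$. By a ray we mean a null line, with direction $\ell=(1,\vartheta)$, together with one of the two covectors $\xi\in\mathbb S^3$ dual to a multiple of $\ell$. On each ray keep the connected component of its intersection with $O$ that meets $B_p^2$. These intervals fill an open subset of $\{(x,\xi):x\in O,\ \xi\text{ null}\}$. By Lemma \ref{transport}, on this subset
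\[
d\mu=\mathcal M\,dt\,d\nu .
\]
Here $\nu$ is a positive measure on $\mathcal R$, and $\mathcal M=\sum_i\Pi_i\otimes\bar\Pi_i$ depends only on the ray, the $\Pi_i$ being polarizations. Put
\[
\mathcal E_q=\rho_q^{-2}e_q^{2s-1}\sum_i|\Pi_i|_q^2 .
\]

In the chart $\Phi_q$ the covector $\xi$ has length $\approx\rho_q|\ell|_q\approx e_q$, and $dz\approx\rho_q^{-4}dt\,dx$. So by \eqref{mu}, the contribution of our intervals to $\lim\|\chi v_q^n\|^2_{H^s(\R^4)}$, for a cutoff $\chi(z)$, is comparable to
\[
\iint\chi^2\rho_q^{-4}e_q^{2s}\sum_i|\Pi_i|_q^2\,dt\,d\nu .
\]
A ray spends a time $\les\rho_q/|\ell|_q\approx\rho_q^2/e_q$ in $B_q^2$. If it meets $B_q^{1/8}$, it spends a time $\gtrsim\rho_q^2/e_q$ in $B_q^{1/4}$.

The \emph{past segment} of a ray in $\mathcal R$ consists of its points in $\mathcal Q$ which precede one of its points in $B_p^2$. It is connected and lies in $O$. Let $\mathcal R_j$ be the set of rays whose past segment meets $B_{q_j}^{1/8}$. For such a ray, the intersection with $B_{q_j}^{1/2}$ belongs to the component that we kept. We take first $q=p$ and a cutoff in $B^2$ equal to $1$ on $B$, and then $q=q_j$ and a cutoff in $B^{1/2}$ equal to $1$ on $B^{1/4}$. Then \eqref{vj} gives
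\begin{equation}\label{flux}
\kappa^2W_p^2\les\int_{\mathcal R}\mathcal E_p\,d\nu,\qquad\int_{\mathcal R_j}\mathcal E_{q_j}\,d\nu\les W_{q_j}^2 .
\end{equation}

\emph{Conclusion.} The function $\TT$ varies by at least $L-1$ on each past segment, and by at most $1$ on each box. The boxes $B_{q_j}^{1/8}$ cover $\mathcal Q$, so each ray belongs to at least $L-1$ of the sets $\mathcal R_j$. By Lemma \ref{ray} and \eqref{flux},
\[
(L-1)\kappa^2W_p^2\les\sum_j\int_{\mathcal R_j}\mathcal E_p\,d\nu\les\sum_jK_{q_j}\int_{\mathcal R_j}\mathcal E_{q_j}\,d\nu\les\sum_jK_{q_j}W_{q_j}^2\les W_p^2 .\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{main2}}
We claim that the following holds for every sufficiently large integer $n$. If $0<\ve\le n^{-2}$, and the solution exists on $\Omega_k$ with $\|\phi\|_k\le n\ve$, then it exists on $\Omega_{k+1}$ and $\|\phi\|_{k+1}\le n\ve$.

Otherwise there are counterexamples $\phi^n$, $\ve_n$, $k_n$ for infinitely many $n$. By Lemma \ref{cont}, for large $n$ they extend to $\Omega_{k_n+7}$, with norm at most $M_n=C_7n\ve_n$. Here $M_n\to0$ and $\ve_n/M_n\to0$. Every box $B_p$ that meets $\Omega_{k_n+1}$ has $\TT_p\le k_n+2$. So Proposition \ref{high} shows that $\|\phi^n\|_{k_n+1}/(n\ve_n)\to0$. This contradiction proves the claim.

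Fix $n$ so large that the claim holds and that Lemma \ref{start} gives $\|\phi\|_0\le n\ve$. By induction, $\|\phi\|_k\le n\ve$ for all $k$. This proves Theorem \ref{main2}. \qed

\section{Geodesic completeness}

Theorem \ref{main2} and its time reversal give a solution of \eqref{E} on $\R^{1+3}$ in wave coordinates. By the remarks at the end of Section 6, $\{t=0\}$ is a Cauchy surface. The bound \eqref{conv} follows from \eqref{mainest}, with $\lambda_p=c_0\rho_p\gtrsim V^{(1+a)/2}$. It implies \eqref{point}, because $|L|\approx\ga^{-1}$, $|S_i|=1$ and $|\Lb|\approx\ga$. A timelike geodesically complete space-time has no proper smooth extension. So the next proposition, with its time reversal, finishes the proof of Theorem \ref{main}.

\begin{prop}
Every future directed causal geodesic of $g$ that starts in $\{t\ge0\}$ is future complete.
\end{prop}

\begin{proof}
Let $P$ be the tangent and $\lambda\ge0$ the affine parameter. Let $\kappa=-g(P,P)\ge0$, a constant, and $e=-m(X,P)$. Since $|g-m|\les\ve W$, there is at each point a future $m$-causal vector $P'$ with $|P-P'|\les\ve W|P|$. By Lemma \ref{geom},
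\[
e\approx\rho|P|,\qquad\dot\TT\approx e/\rho^2,\qquad|P|^2\approx e\,\dot\TT .
\]
Since $\dot X=P+\dot A\pa_t$,
\[
\dot e=-m(P,P)+\dot A\,P^0-m(X,\dot P).
\]
The first term is $\kappa+O(\ve W|P|^2)$. The last is $O(\rho|\pa g||P|^2)$, by the geodesic equation. For the second, \eqref{dA}, Lemma \ref{geom}(i) and $V^{2a}\le U^2$ give
\[
dA(P')\,P'^0\le a\,\frac{dV(P')}V\,UP'^0\le-a\,\frac{dV(P')}V\,m(X,P').
\]
Replacing $P'$ by $P$ changes both ends by $O(\ve W|P|^2)$, because $|dA|\,|dt|+|dV|\,|X|/V\les1$. Therefore
\begin{equation}\label{ode}
\frac d{d\lambda}\big(V^{-a}e\big)\le\kappa+C\big(\ve W+\rho|\pa g|\big)\,\dot\TT\,V^{-a}e .
\end{equation}

Let $p$ be a point of the geodesic with $\TT_p\ge0$. The construction in Lemma \ref{cont}, together with Proposition \ref{local}, gives $\|\pa\phi_p\|_{L^2L^\infty(B^{c/8})}\les(\ve W_p)^{1/2}$. In this ball $d\TT\approx dz^0$ along the geodesic. So the integral of $\rho|\pa g|\,d\TT$ over an interval of fixed length about $\TT_p$ is $\les W_p^{1/2}$. Since $A\gtrsim1/V$, we have $\exp\TT\les V^2$, and hence $W\les\exp(-\de\TT/2)$. It follows that $\int(\ve W+\rho|\pa g|)\,d\TT$ is finite over the whole geodesic.

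Gronwall's inequality applied to \eqref{ode} gives $e\le C(1+\lambda)V^a$, with $C$ depending on the geodesic. As $V^a\les\rho^2$, we get $\dot\TT\le C(1+\lambda)$. Thus $\TT$ is bounded on bounded intervals of $\lambda$. By Lemma \ref{geom} so are $V$ and $P$, and the geodesic can be continued.
\end{proof}

\section{Appendix A. Transport of the defect measure}

\begin{proof}[Proof of Lemma \ref{transport}]
Let $\chi\in C_c^\infty(O)$. By Rellich's theorem $\chi v^n\to0$ in $H^2(\R^4)$. Since $s>2$, the products $H^s\cdot H^{s-2}$ and $H^{s-1}\cdot H^{s-1}$ lie in $H^{s-2}(\R^4)$. So \eqref{red} shows that $\Box(\chi v^n)\to0$ in $H^{s-2}$. Taking $\beta=(\xi^\alpha\xi_\alpha)^2$ in \eqref{mu} gives (a). By \eqref{wc}, the divergence of the tensor part of $\chi v^n$ tends to $0$ in $H^{s-1}$. This gives (b) in the same way.

The statement (c) is local. Let $\chi=1$ on the Euclidean ball of radius $10\varrho\le1$ about a point $(t_0,x_0)\in O$. Choose times $t_n\in[t_0-2\varrho,t_0-\varrho]$ at which $(\chi v^n)[t_n]$ is bounded in $H^s\times H^{s-1}$. By the trace theorem these data tend to $0$ in $H^1\times L^2$. Let $\sigma_n\tilde v^n$ be the solution given by Proposition \ref{local} with data $\sigma_n(\chi v^n)[t_n]$. Then $\tilde v^n=v^n$ on the ball $O'$ of radius $\varrho$ about $(t_0,x_0)$. On the slab $|t-t_0|\le1$,
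\begin{equation}\label{tilde}
\tilde v^n[t]\text{ is bounded in }H^s\times H^{s-1},\qquad\sigma_n\|\pa\tilde v^n\|_{L^2L^\infty}\to0 .
\end{equation}
By \eqref{energy} and interpolation, $\tilde v^n[t]\to0$ in $H^{s-1}\times H^{s-2}$, uniformly in $t$. Write the equation as
\[
G_n^{\alpha\beta}\pa_\alpha\pa_\beta\tilde v^n=\sigma_nQ(\sigma_n\tilde v^n)(\pa\tilde v^n,\pa\tilde v^n),\qquad G_n=G(\sigma_n\tilde v^n),\quad G_n^{00}=-1 .
\]

Let $P_0(\xi')$ be homogeneous of degree $s-1$ and smooth for $\xi'\ne0$. Let $P$ be a Fourier multiplier in the space variables with a smooth symbol equal to $P_0$ for $|\xi'|\ge1$. We have $[P,f]\pa_jH=[P\pa_j,f]H-P(H\pa_jf)$. So the Kato--Ponce and Moser inequalities \cite[Chapter 3]{Tay} give
\[
\|[P,f]\pa_jH\|_{L^2}\le C\big(\|f\|_{W^{1,\infty}}\|H\|_{H^{s-1}}+\|f\|_{H^s}\|H\|_{L^\infty}\big).
\]
Let $f_n=P(\mathbf c\cdot\tilde v^n)$, where $\mathbf c$ is a constant complex vector. Apply the last inequality with $f=G_n-m$ and $H=\pa\tilde v^n$, and the Moser inequality to the quadratic term. By \eqref{tilde},
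\[
\|G_n^{\alpha\beta}\pa_\alpha\pa_\beta f_n(t)\|_{L^2}\le C\sigma_n\big(1+\|\pa\tilde v^n(t)\|_{L^\infty}\big),
\]
and the right side tends to $0$ in $L^1_t$. Also $\pa f_n$ is bounded in $L^\infty L^2$, $G_n\to m$ uniformly, and $\pa G_n\to0$ in $L^1L^\infty$. The divergence identity for the energy-momentum tensor of $f_n$ therefore gives, for real $\theta\in C_c^\infty(O')$ and each index $\nu$,
\begin{equation}\label{T}
\operatorname{Re}\int\Big(\pa^\alpha f_n\,\pa_\nu\bar f_n\,\pa_\alpha\theta-\tfrac12\pa^\alpha f_n\,\pa_\alpha\bar f_n\,\pa_\nu\theta\Big)\,dt\,dx\to0 .
\end{equation}

For $\theta'\in C_c^\infty(O')$, the difference between $\theta'\pa_\alpha f_n$ and $\pa_\alpha P(\theta'\mathbf c\cdot v^n)$ is bounded in $L^2$ by the $H^{s-1}\times H^{s-2}$ norm of $\tilde v^n[t]$, so it tends to $0$. Replacing $P$ by $P_0$ makes an error bounded by $\|\theta'v^n\|_{H^1}\to0$. The function $\xi_\alpha\xi_\beta|P_0(\xi')|^2$ is continuous on $\mathbb S^3$. Thus \eqref{mu} applies to \eqref{T}, and with (a) it yields
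\[
\int\xi^\alpha\pa_\alpha\theta\ \xi_\nu|P_0(\xi')|^2\,d\mu_{\mathbf c}=0,
\]
where $\mu_{\mathbf c}$ is the defect measure of $\mathbf c\cdot v^n$. The null covectors in $\mathbb S^3$ form the two spheres $\xi_0=\pm|\xi'|$, on which $2\sum\xi_j^2=1$. So the functions $\xi_j|P_0|^2$ span the smooth functions on these spheres which are even in $\xi_0$, and the functions $\xi_0|P_0|^2$ span the odd ones. Hence $\xi^\alpha\pa_\alpha\mu_{\mathbf c}=0$ for every $\mathbf c$. The measures $\mu_{\mathbf c}$ determine $\mu$ linearly, so (c) follows.
\end{proof}

\section{Appendix B. Rough initial data}

\begin{proof}[Proof of Corollary \ref{rough}]
We keep the exponents \eqref{param}, so that $0<\tau<1$. We first show that the data are a limit, in the norm \eqref{small}, of smooth solutions of the constraints. Given any small $(g_0-g_E,k_0,\psi_0,\psi_1)$, we look for a solution of \eqref{constr} of the form
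\begin{equation}\label{ansatz}
\Big((1+f)g_0,\ \ {k_0}_{ij}+\pa_iY_j+\pa_jY_i-\tfrac12(g_E)_{ij}\,\pa_lY_l,\ \ \psi_0,\ \psi_1\Big),\qquad f,Y\in H^s_\tau .
\end{equation}
The constraints define a smooth map into $H^{s-2}_{\tau+2}$. Its derivative with respect to $(f,Y)$ at the trivial data is $(-2\Delta f,\Delta Y)$. For $0<\tau<1$ the operator $\Delta:H^s_\tau\to H^{s-2}_{\tau+2}$ is an isomorphism, whose inverse is the Newton potential.

By the implicit function theorem there is a unique small solution $(f,Y)$. It depends continuously on the data, and it vanishes if the data already satisfy \eqref{constr}. It solves an elliptic system whose lower order terms are at most quadratic in $(\pa f,\pa Y)$. These terms lie in $L^\sigma_{loc}$ for some $\sigma>3$. So if the data are smooth, $(f,Y)$ belongs to $W^{2,\sigma}_{loc}\subset C^1$, and then to $C^\infty$ by elliptic regularity.

Smooth functions are dense in $H^s_\tau$ and in $H^{s-1}_{\tau+1}$, as one sees by mollifying separately on each dyadic annulus. Mollifying the given data and correcting them by \eqref{ansatz} gives the required approximation.

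By Theorem \ref{main}, the corresponding solutions are bounded in $H^s_{loc}(\R^{1+3})$ and obey \eqref{conv} uniformly. A subsequence converges in $H^2_{loc}$ and locally uniformly. This is enough to pass to the limit in \eqref{E}, in \eqref{wc} and in the Cauchy data. The estimates persist by weak lower semicontinuity.
\end{proof}

The correction \eqref{ansatz} changes neither the scalar field data nor the Euclidean transverse traceless part of $k_0$. It therefore also shows that Theorem \ref{main} applies to data, including vacuum data, whose norms of any order higher than that in \eqref{small} are arbitrarily large.

\begin{thebibliography}{LOW}
\bibitem[BC]{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).
\bibitem[Bi]{Bi} L. Bieri, \emph{An extension of the stability theorem of the Minkowski space in general relativity}, J. Differential Geom. 86 (2010).
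\bibitem[Bl]{Bl} L. Blanchet, \emph{Gravitational radiation from post-Newtonian sources and inspiralling compact binaries}, Living Rev. Relativ. 17 (2014).
\bibitem[CB]{CB} Y. Choquet-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. 88 (1952).
\bibitem[CK]{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton Univ. Press, 1993.
\bibitem[EL]{EL} B. Ettinger and H. Lindblad, \emph{A sharp counterexample to local existence of low regularity solutions to Einstein equations in wave coordinates}, Ann. of Math. 185 (2017).
\bibitem[FM]{FM} G. Francfort and F. Murat, \emph{Oscillations and energy densities in the wave equation}, Comm. PDE 17 (1992).
\bibitem[Ge]{Ge} P. G\'erard, \emph{Microlocal defect measures}, Comm. PDE 16 (1991).
\bibitem[HV]{HV} P. Hintz and A. Vasy, \emph{Stability of Minkowski space and polyhomogeneity of the metric}, Ann. PDE 6 (2020).
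\bibitem[HL]{HL} C. Huneau and J. Luk, \emph{Burnett's conjecture in generalized wave coordinates}, preprint, 2024.
\bibitem[IP]{IP} A. Ionescu and B. Pausader, \emph{The Einstein-Klein-Gordon coupled system: global stability of the Minkowski solution}, Princeton Univ. Press, 2022.
\bibitem[K1]{K1} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985).
\bibitem[K2]{K2} S. Klainerman, \emph{Geometric and Fourier methods in nonlinear wave equations}, lecture notes, IPAM, 2001.
\bibitem[KR]{KR} S. Klainerman and I. Rodnianski, \emph{Rough solutions of the Einstein-vacuum equations}, Ann. of Math. 161 (2005).
\bibitem[KRS]{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015).
\bibitem[Le]{Le} G. Lebeau, \emph{\'Equation des ondes amorties}, in Algebraic and geometric methods in mathematical physics, Kluwer, 1996.
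\bibitem[LM]{LM} P. LeFloch and Y. Ma, \emph{The hyperboloidal foliation method}, World Scientific, 2014.
\bibitem[LR]{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010).
\bibitem[LOW]{LOW} J. Luk, S.-J. Oh and C. Warnick, \emph{Stability of the Minkowski spacetime in Newman-Unti gauge}, arXiv:2606.31090.
\bibitem[S1]{S1} D. Shen, \emph{Global stability of Minkowski spacetime with minimal decay}, arXiv:2310.07483.
\bibitem[S2]{S2} D. Shen, \emph{Global stability of Minkowski spacetime with borderline decay}, arXiv:2611.36865.
\bibitem[SW]{SW} D. Shen and J. Wan, \emph{Sharp decay and regularity thresholds for Minkowski stability in spherical symmetry}, arXiv:2611.34283.
\bibitem[ST]{ST} H. Smith and D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. 162 (2005).
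\bibitem[Ta]{Ta} L. Tartar, \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
\bibitem[Tt]{Tt} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Tay]{Tay} M. Taylor, \emph{Pseudodifferential operators and nonlinear PDE}, Birkh\"auser, 1991.
\bibitem[Wo]{Wo} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\end{thebibliography}

\end{document}
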